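\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nnz}{nnz}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\wO}{\widetilde O}
\newcommand{\sq}[1]{\|#1\|_{\square}}

\title{Deterministic Matrix Signing and Spectral Sparsification\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Song and Yue~\cite{sy26} found Kadison--Singer signings in deterministic polynomial time. We show that, at a polynomial loss in the discrepancy, sparse matrices can be signed deterministically in time close to the input size. This derandomizes fast spectral sparsification. For every fixed $\eta>0$, we give a deterministic algorithm that computes a $(1\pm\eps)$-spectral sparsifier of a graph with $n$ vertices, $m$ edges and polynomially bounded weights in $\wO(mn^\eta)$ time. The sparsifier is a reweighted subgraph with $n(\log n/\eps)^{O_\eta(1)}$ edges. We also maintain such a sparsifier deterministically under edge insertions and deletions, in $\wO(n^\eta)$ amortized time per update. The main tool is a sparse substitute for the trace method: a nearly linear number of short closed walks whose signs bound the norm of every signing.
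\end{abstract}

\section{Introduction}

The discrepancy of symmetric matrices $A_1,\ldots,A_m$ under signs $s\in\{\pm1\}^m$ is the operator norm $\|\sum_is_iA_i\|$. When it is small, the two sign classes split $\sum_iA_i$ into nearly equal halves. Marcus, Spielman, and Srivastava~\cite{mss15} solved the Kadison--Singer problem in Weaver's form~\cite{w04}: if $A_i=a_ia_i^*$, $\sum_iA_i=I$ and $\|a_i\|^2\le\alpha$, some signing has discrepancy $O(\sqrt\alpha)$. Song and Yue~\cite{sy26}, Ezeunala and Jiang~\cite{ej26}, and Kathuria~\cite{k26} made this constructive; see also~\cite{jss26}. In dimension $n$, the deterministic algorithm of~\cite{sy26} takes $\wO(mn^2+n^{4.75})$ operations, and its authors ask for running times closer to the input size.

A central algorithmic use of such halving is graph sparsification. For an edge $e=uv$, put $L_e:=(e_u-e_v)(e_u-e_v)^\top$. A graph $G$ with edge weights $w_e$ has Laplacian $L_G:=\sum_ew_eL_e$. A reweighted subgraph $H$ is a \emph{$(1\pm\eps)$-spectral sparsifier} if
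\begin{equation}\label{eq:sparsifier}
(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G.
\end{equation}
Spielman and Teng~\cite{st11} introduced this notion and constructed sparsifiers with $\wO(n/\eps^2)$ edges in randomized nearly linear time. Later randomized algorithms reached $O(n\log n/\eps^2)$ and $O(n/\eps^2)$ edges~\cite{ss11,ls17}.

Deterministic algorithms have been either slow or inaccurate. Batson, Spielman, and Srivastava~\cite{bss12} obtain $O(n/\eps^2)$ edges in $O(mn^3/\eps^2)$ time, and Zouzias~\cite{z12} improved the running time to another large polynomial. Li and Vaughn~\cite{lv26} recently reached almost-linear time on dense graphs, with an additive term of order $n^2$. Chuzhoy et al.~\cite{cgl20} run in time $m^{1+\eta}$, but approximate $L_G$ only within a polylogarithmic factor. To our knowledge, no deterministic algorithm achieved Eq.~\eqref{eq:sparsifier} with $n^{1+o(1)}$ edges in time close to $m$ at all densities.

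A similar gap appears for dynamic graphs. Abraham et al.~\cite{adk16} maintain Eq.~\eqref{eq:sparsifier} in polylogarithmic update time, provided that the updates do not depend on the algorithm's random choices. For updates chosen adaptively from the output, Bernstein et al.~\cite{bbg22} maintain a polylogarithmic spectral approximation. We know of no earlier $(1\pm\eps)$ guarantee against adaptive updates with update time $n^\eta$ for every $\eta>0$, even using randomness.

\subsection{Our Results}

We close both gaps.

\begin{theorem}[Informal version of Theorem~\ref{thm:graph}, static and dynamic sparsification]\label{thm:intro-graph}
Fix $\eta>0$ and consider graphs with polynomially bounded weights. A deterministic algorithm maintains a $(1\pm\eps)$-spectral sparsifier with $n(\log n/\eps)^{O_\eta(1)}$ edges under edge insertions and deletions, in $\wO(n^\eta)$ amortized time per update. In particular, such a sparsifier of a graph with $m$ edges can be computed deterministically in $\wO(mn^\eta)$ time.
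\end{theorem}

Because the algorithm is deterministic, the updates may depend arbitrarily on its past outputs. For constant $\eps$, letting $\eta$ tend to zero sufficiently slowly gives $n^{1+o(1)}$ edges, $m\cdot n^{o(1)}$ construction time and $n^{o(1)}$ update time.

The proof rests on a signing theorem for matrices of arbitrary rank. Write $|A|$ for the entrywise absolute value of $A$. Call a family of symmetric matrices \emph{$\delta$-small} if all row sums of $\sum_i|A_i|$ are at most $1$ and all row sums of each $|A_i|$ are at most $\delta$.

\begin{theorem}[Informal version of Theorem~\ref{thm:sign}, matrix signing]\label{thm:intro-sign}
Fix $\eta>0$. For a $\delta$-small family of $n\times n$ matrices with $N$ nonzero entries in total and $\delta\ge1/n$, a deterministic algorithm finds signs with
\[
\Big\|\sum_is_iA_i\Big\|\le C(\delta\log^2n)^c
\]
in $\wO(Nn^\eta)$ time. The constants $C,c>0$ depend only on $\eta$.
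\end{theorem}

The theorem covers edge signings of $d$-regular graphs, studied by Bilu and Linial~\cite{bl06}, with $\delta=1/d$. It also covers signings of the generators of a Cayley or Schreier graph, for which the deterministic method of Wigderson and Xiao~\cite{wx08} evaluates dense matrix exponentials.

Theorem~\ref{thm:intro-sign} does not subsume~\cite{sy26}. Its normalization involves absolute values, its exponent $c$ is small, and its bound depends on $n$. Some dependence on $n$ is necessary at arbitrary rank, as one sees from $1/\delta$ diagonal matrices whose entries $\pm\delta$ run through all sign patterns. We do not obtain the Kadison--Singer bound, or $O(n/\eps^2)$ edges, in deterministic almost-linear time. The exponent hidden in $O_\eta(1)$ grows very quickly as $\eta$ decreases.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the ideas. Section~\ref{sec:large} signs matrices of polynomially large degree, and Section~\ref{sec:small} removes that restriction. Section~\ref{sec:graph} proves the graph results. Section~\ref{sec:precision} comments on numerical precision.

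\section{Technical overview}\label{sec:overview}

Section~\ref{sec:ov1} describes the norm certificate. Section~\ref{sec:ov2} explains how to lower the degree requirement, and Section~\ref{sec:ov3} turns to updates.

\subsection{A sparse trace method}\label{sec:ov1}

Let $B(s)$ be the signed adjacency matrix of a $d$-regular graph. The trace method bounds $\|B\|$ by $(\tr B^{2\ell})^{1/2\ell}$. This is useful only when $d^\ell$ exceeds $n$, and by then $B^\ell$ may have $n^2$ nonzero entries.

We replace squaring by an upper bound that stays sparse. Cut the columns into $R$ blocks, and cut each row into groups of at most $k$ entries, each group inside one block. If $d\ge kR$, a row has at most $2d/k$ groups. Writing $b_g$ for the vector of a group, Cauchy--Schwarz gives
\[
B^\top B\preceq\frac{2d}{k}\sum_gb_gb_g^\top.
\]
The sum on the right has only $k$ times as many terms as $B$, and it is \emph{block diagonal}. Take $R=n^{1/j}$ and repeat inside the blocks. After $j$ rounds the matrix is diagonal, and each entry is a sum of signs of closed walks of length $2^j$. The number $k$ depends only on $j$ and the target accuracy. By choosing the groups with care, we make every walk use distinct edges, so its sign has mean zero. Conditional expectations then make most diagonal entries small, and multiplicative weights deal with the others.

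The idea of matching one block of digits at a time while doubling the length comes from the algorithms of Blum, Kalai, and Wasserman~\cite{bkw03} and Wagner~\cite{w02}. Sparse replacements for squaring appear in~\cite{rv05,ps14}. Our contribution is to use this matching to certify an operator norm.

\subsection{From large degree to polylogarithmic degree}\label{sec:ov2}

The certificate needs $d\ge n^{1/j}$, but this already lets us sparsify any explicit matrix with bounded absolute row and column sums. We can therefore approximate high powers of a given signed sum, and test which of its columns are responsible for a large norm. Candidate signings come from a small-bias space, as in~\cite{bl06,dmvz20}. Our space has only $n^{O(\eta)}$ members, so none of them need be good on all columns. We show that one of them passes the test on most columns, which suffices.

\begin{algorithm}[ht]
\caption{Simplified deterministic signing}
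\begin{algorithmic}[1]
\State Split the matrices into balanced batches and give every column weight $1$.\Comment{Lemma~\ref{lem:boost}}
\For{each batch}
\For{each signing in a small-bias space}
\State Approximate a high power of the signed sum by a sparse matrix.\Comment{Lemma~\ref{lem:entries}}
\State Test its columns.\Comment{Lemma~\ref{lem:test}}
\EndFor
\State Keep the signing whose rejected columns weigh least, and double their weights.
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Static and dynamic graphs}\label{sec:ov3}

As in~\cite{st11}, we decompose the graph into expanders, where an error that is small relative to the degrees is also small relative to the Laplacian. As in~\cite{bbg22}, we keep the expanders in buckets of doubling sizes and prune them after deletions. We sample at rate $1/R$, with $R$ as large as $n^\eta$. One deletion may force about $R$ edges to be processed again, but only a $1/R$ fraction of them enter the sample. The sample therefore changes by polylogarithmically many edges per update, and we can afford to sparsify it recursively.

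\section{A signing algorithm for large degree}\label{sec:large}

Section~\ref{sec:large-main} states the bound. Section~\ref{sec:boost} reduces it to controlling most columns, and Section~\ref{sec:cert} builds the certificate. Section~\ref{sec:entries} deduces a sparsification routine for matrices.

\subsection{Main discrepancy bound}\label{sec:large-main}

Logarithms have base two, and $n\ge2$ is an upper bound on the order of the matrices. We discard indices whose rows and columns are zero throughout the input. We count arithmetic operations, comparisons and roundings, and $\wO$ hides polylogarithmic factors in $n$ and the input size. Constants may depend on the fixed parameters $j$ and $\eta$.

Let $\sq M$ be the largest row or column sum of $|M|$, and let $|M|_1:=\sum_{u,v}|M_{uv}|$. The Schur test says that $\|M\|^2$ is at most the largest row sum of $|M|$ times its largest column sum. In particular $\|M\|\le\sq M$. We write $\Pi_S$ for the coordinate projection onto a set $S$, and $w(S):=\sum_{v\in S}w_v$.

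\begin{theorem}[Large degree]\label{thm:large}
For every integer $j\ge1$ there is a constant $C$ with the following property. Let $B_1,\ldots,B_m$ be symmetric integer matrices with $|B_i|_1\le4$ and $\sq{\sum_i|B_i|}\le d$. If $0<\eps<1/2$ and $d\ge n^{1/j}(\log n/\eps)^C$, then a deterministic algorithm finds signs with $\|\sum_is_iB_i\|\le5\eps d$ in $\wO(m\eps^{-C})$ operations.
\end{theorem}
\begin{proof}
The matrices $B_i/d$ are $(4/d)$-small. Apply Lemma~\ref{lem:boost} to them. Each batch satisfies the row bound of Lemma~\ref{lem:cert} with $d_0:=2d/T$, and that lemma supplies the procedure required in Eq.~\eqref{eq:oracle}. The numerical hypotheses of both lemmas hold when $C$ is large enough.
\end{proof}

\subsection{From most columns to all columns}\label{sec:boost}

\begin{lemma}[Batches and boosting]\label{lem:boost}
Let $0<\eps<1/2$ and $T:=\lceil\eps^{-2}\log(2n)\rceil$. Let $A_1,\ldots,A_m$ be a $\delta$-small family with $N$ nonzero entries, where $\delta\le1/(2T\log(nT))$. In $O(NT)$ operations we can partition $[m]$ into batches $I_1,\ldots,I_T$ with $\sq{\sum_{i\in I_t}|A_i|}\le2/T$.

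Suppose that a procedure, given $t$ and column weights $w_v\in\{2^0,\ldots,2^T\}$ of total $\bar w$, returns signs on $I_t$ and a set $S$ such that
\begin{equation}\label{eq:oracle}
\|M_t\Pi_S\|\le\eps,\qquad w(S^c)\le\eps^2\bar w,\qquad\text{where } M_t:=\frac T2\sum_{i\in I_t}s_iA_i.
\end{equation}
Then $T$ calls to the procedure give signs with $\|\sum_is_iA_i\|\le5\eps$.
\end{lemma}
\begin{proof}
Put $\kappa:=1/(2T\log(nT))$, and let $a_{iv}\le\kappa$ be the sum of row $v$ of $|A_i|$. For a uniformly random partition,
\[
\E\sum_{v,t}\prod_{i\in I_t}\Big(1+\frac{a_{iv}}\kappa\Big)=\sum_{v,t}\prod_i\Big(1+\frac{a_{iv}}{\kappa T}\Big)\le nTe^{1/(\kappa T)}.
\]
Assign the matrices one at a time without increasing the conditional expectation. Matrix $i$ costs $O(T\nnz(A_i))$ operations. Since $1+x\ge2^x$ on $[0,1]$, the resulting partition satisfies
\[
\sum_{i\in I_t}a_{iv}\le\kappa\log(nT)+\frac{\log e}T<\frac2T.
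\]

Now process the batches in order, and let $S_t$ be the set returned for batch $t$. Use $w_v:=2^{c_v}$, where $c_v$ counts the earlier batches with $v\notin S_t$. Each call multiplies the total weight by at most $1+\eps^2$. At the end, therefore,
\[
c_v\le\log n+\eps^2T\log e\le3\eps^2T.
\]
We have
\[
\sum_is_iA_i=\frac2T\sum_tM_t\Pi_{S_t}+\frac2T\sum_tM_t\Pi_{S_t^c}.
\]
The first term has norm at most $2\eps$. The second has absolute row sums at most $1$ and absolute column sums at most $6\eps^2$. By the Schur test, its norm is at most $\sqrt6\,\eps$.
\end{proof}

\subsection{The certificate}\label{sec:cert}

\begin{lemma}[Sparse trace method]\label{lem:cert}
Let $0<\eps<1/2$, and define
\[
R:=\lceil n^{1/j}\rceil,\qquad\theta:=(\eps/4)^{2^j},\qquad k:=\lceil1/(\eps^2\theta)\rceil.
\]
Let $B_1,\ldots,B_m$ be symmetric integer matrices with $|B_i|_1\le4$ and $\sq{\sum_i|B_i|}\le d_0$, where $d_0\ge4^jkR$. Given positive column weights of total $\bar w$, we can find signs and a set $S$ with
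\[
\Big\|\sum_is_iB_i\Pi_S\Big\|\le\eps d_0,\qquad w(S^c)\le\eps^2\bar w.
\]
This takes $\wO(mk^{2j})$ operations besides reading the weights.
\end{lemma}
\begin{proof}
Write each index as a string of $j$ digits in base $R$. An \emph{arc} $a$ consists of a row $r(a)$, a column $c(a)$, a sign $\sigma_a$ and a set of variables $J_a\subseteq[m]$. Its value is $\chi_a(s):=\sigma_a\prod_{i\in J_a}s_i$. For $h=0,\ldots,j$ we construct a list of arcs, which defines the matrix
\[
B^{(h)}(s):=\sum_a\chi_a(s)\,e_{r(a)}e_{c(a)}^\top.
\]
The list at level $h$ will satisfy three invariants.
\begin{enumerate}
\item[(a)] The row and column of each arc agree in their first $h$ digits.
\item[(b)] Each row and each column contains at most $d_h:=k^hd_0$ arcs.
\item[(c)] We have $1\le|J_a|\le2^h$, and each variable occurs in at most $4(2k)^h$ arcs.
\end{enumerate}
At level $0$, an entry $z$ of $B_i$ gives $|z|$ arcs with the sign of $z$ and with $J_a=\{i\}$. Thus $B^{(0)}=\sum_is_iB_i$.

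\emph{Forming the next level.} Let $h<j$. By (c), an arc shares a variable with fewer than $4(4k)^h$ other arcs. Color the arcs greedily with $4(4k)^h$ colors so that arcs of the same color have disjoint variable sets. In each row, classify the arcs by their color and by digit $h+1$ of their column. Cut each class into groups of $k$ arcs and at most one smaller group. The number of groups in a row is at most
\[
\frac{d_h}k+4R(4k)^h\le\frac{2d_h}k,
\]
because $d_0\ge4^{h+1}kR$.

For each ordered pair $a\ne a'$ in a common group, create an arc with row $c(a)$, column $c(a')$, sign $\sigma_a\sigma_{a'}$ and variable set $J_a\cup J_{a'}$. The union is disjoint, so the new arc has value $\chi_a\chi_{a'}$. Its row and column agree in their first $h+1$ digits. Each old arc is the first member of fewer than $k$ pairs and the second member of fewer than $k$ pairs. This proves (a)--(c) at level $h+1$.

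\emph{Comparing consecutive levels.} For a group $g$, put $b_g:=\sum_{a\in g}\chi_ae_{c(a)}$. Then $\sum_gb_gb_g^\top$ equals $B^{(h+1)}$ plus the diagonal matrix that counts the level-$h$ arcs in each column. Hence
\[
0\preceq\sum_gb_gb_g^\top\preceq B^{(h+1)}+d_hI.
\]
Each row of $B^{(h)}$ is a sum of at most $2d_h/k$ vectors $b_g$. Put $M_h:=B^{(h)}/d_h$. Cauchy--Schwarz gives, for every signing,
\begin{equation}\label{eq:level}
0\preceq M_h^\top M_h\preceq2\Big(M_{h+1}+\frac1kI\Big).
\end{equation}

\emph{Choosing the signs.} By (a), the matrix $M_j$ is diagonal. By Eq.~\eqref{eq:level}, the numbers $p_v:=(M_j)_{vv}+1/k$ are nonnegative. By (c), the polynomial $\sum_vw_v(M_j)_{vv}$ has no constant term. Assign each of its monomials to its last variable. Fix $s_1,s_2,\ldots$ in order so that the monomials assigned to each variable have a nonpositive sum. Then $\sum_vw_vp_v\le\bar w/k$. By Markov's inequality, the set $S:=\{v:p_v\le\theta\}$ satisfies $w(S^c)\le\bar w/(k\theta)\le\eps^2\bar w$.

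\emph{Bounding the norm.} Put $x_h:=\|M_h\Pi_S\|$. Multiplying Eq.~\eqref{eq:level} by $\Pi_S$ on both sides gives
\[
x_{j-1}^2\le2\theta,\qquad x_h^2\le2(x_{h+1}+1/k).
\]
The numbers $y_h:=4(\theta/4)^{2^{h-j}}$ satisfy $y_j=\theta$, $y_h^2=4y_{h+1}$ and $y_h\ge1/k$. Downward induction gives $x_h\le y_h$ for $h<j$. In particular $x_0\le4\theta^{2^{-j}}=\eps$.

Level $h$ has at most $4mk^h$ arcs, and coloring one of them costs $O(k^h)$ operations. This gives the running time.
\end{proof}

\subsection{Sparsifying the entries of a matrix}\label{sec:entries}

We apply Theorem~\ref{thm:large} to one binary digit at a time, following the rounding scheme of~\cite{lsv86}.

\begin{lemma}[Entry sparsification]\label{lem:entries}
For every $j\ge1$ there is a constant $C_1$ with the following property. Given a real matrix $M$ with $\sq M\le1$ and $\lambda\in[1/n,1/2]$, we can compute in $\wO(\nnz(M)\lambda^{-C_1})$ operations a matrix $M'$ such that
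\[
\sq{M'}\le1,\qquad\|M'-M/2\|\le\lambda.
\]
The support of $M'$ lies in that of $M$, and $M'$ has at most $n^{1/j}(\log n/\lambda)^{C_1}$ nonzero entries in each row and column.
\end{lemma}
\begin{proof}
Choose $t_1$ with $4n/\lambda\le2^{t_1}<8n/\lambda$. Obtain $X$ by rounding the entries of $M/2$ toward zero to multiples of $2^{-t_1}$. This changes the matrix by at most $\lambda/4$ in norm. Put $\eps:=\lambda/(10t_1)$. Let $2^{t_0}$ be the least power of two that meets the degree requirement of Theorem~\ref{thm:large} for order $4n$ and this $\eps$.

For $t=t_1,\ldots,t_0+1$, consider the entries of $X$ that are odd multiples of $2^{-t}$. As long as $\sq X\le1$, there are at most $2^t$ of them in each row and column. To such an entry $(u,v)$, of sign $\sigma$, associate the matrix
\[
\begin{pmatrix}0&\sigma e_ue_v^\top\\ \sigma e_ve_u^\top&0\end{pmatrix}\oplus e_ue_u^\top\oplus e_ve_v^\top.
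\]
Sign these matrices by Theorem~\ref{thm:large} with $d=2^t$, and add $s_{uv}2^{-t}$ to the absolute value of $X_{uv}$. All entries become multiples of $2^{-t+1}$. The first block shows that $X$ changes by at most $5\eps$ in norm. The other two show that each absolute row or column sum changes by at most $5\eps$.

Over all rounds these changes total at most $\lambda/2$, so $\sq X\le1$ holds throughout. The final matrix $M':=X$ has entries in $2^{-t_0}\mathbb Z$, and hence at most $2^{t_0}$ nonzero entries in each row and column.
\end{proof}

\section{A signing algorithm for polylogarithmic degree}\label{sec:small}

Section~\ref{sec:small-main} states the general bound and fixes the parameters. Section~\ref{sec:test} gives the column test, and Section~\ref{sec:seeds} finds a signing that passes it.

\subsection{Main bound and parameters}\label{sec:small-main}

\begin{theorem}[Formal version of Theorem~\ref{thm:intro-sign}]\label{thm:sign}
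For every $\eta\in(0,1)$ there are $C,c>0$ with the following property. Given a $\delta$-small family of real symmetric matrices of order at most $n$, with $N$ nonzero entries and $\delta\ge1/n$, a deterministic algorithm finds signs with $\|\sum_is_iA_i\|\le C(\delta\log^2n)^c$ in $\wO(Nn^\eta)$ operations.
\end{theorem}

Let $j:=\lceil4/\eta\rceil$, and let $C_1$ be the corresponding constant of Lemma~\ref{lem:entries}. Define
\[
a:=\frac\eta{6C_1+18},\qquad J:=\lceil2/a\rceil,\qquad b:=a2^{-J-1},\qquad c:=\frac b{16},\qquad\lambda:=n^{-a},
\]
and put $\gamma:=\delta\log^2n\ge1/n$. Every signing has norm at most $1$. By enlarging $C$, we may therefore assume that $\gamma$ is below any prescribed positive constant, and hence that $n$ is large.

Write $\mathsf{Sp}(M)$ for the output of Lemma~\ref{lem:entries} with accuracy $\lambda/2$. It has at most $D=\wO(n^{1/j+aC_1})$ nonzero entries in each row and column.

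\subsection{A test for the columns}\label{sec:test}

The next lemma treats an explicit matrix. The set it returns is always safe. That set is also large whenever the matrix is the sum of a term of small norm and a term of small total absolute mass. The algorithm does not need to know this decomposition.

\begin{lemma}[Column test]\label{lem:test}
Let $X$ have order $n'\le n$, satisfy $\sq X\le1$, and have at most $D$ nonzero entries in each row and column. In $\wO(n'D^2\lambda^{-C_1})$ operations we can compute a set $S$ with the following properties.
\begin{enumerate}
\item[(i)] $\|X\Pi_S\|\le8n^{-2b}$.
\item[(ii)] If $X=Y+Z$ and $\|Y\|\le2\lambda$, then $|S^c|\le(3/2)^J|Z|_1/\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R:=\lfloor1/(2\lambda)\rfloor\ge n^{a/2}$, and write each index with $J$ digits in base $R$. A \emph{block of level $h$} is a maximal set of indices with the same first $h$ digits. Starting from $X_0:=X$, we construct matrices $X_h$ that are block diagonal at level $h$ and satisfy $\sq{X_h}\le1$.

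Row $u$ of $X_h$ is supported in $R$ blocks $\pi$ of level $h+1$. Let $x_{u\pi}$ be its restriction to $\pi$, and define
\[
\omega_{u\pi}:=\frac1{\max\{\|x_{u\pi}\|_1,1/R\}},\qquad Q:=\sum_{u,\pi}\omega_{u\pi}x_{u\pi}x_{u\pi}^\top.
\]
The matrix $Q$ is block diagonal at level $h+1$ and has at most $n'D^2$ nonzero entries. Since $\omega_{u\pi}\|x_{u\pi}\|_1\le1$, we have $\sq Q\le1$. Set $X_{h+1}:=\mathsf{Sp}(Q)$. The last matrix $X_J$ is diagonal, and we return
\[
S:=\{v:|(X_J)_{vv}|\le3\lambda\}.
\]

\emph{Proof of (i).} For each $u$ we have $\sum_\pi\omega_{u\pi}^{-1}\le2$. Cauchy--Schwarz gives $X_h^\top X_h\preceq2Q$, and so
\[
\|X_h\Pi_S\|^2\le2\|Q\Pi_S\|\le4\big(\|X_{h+1}\Pi_S\|+\lambda\big).
\]
The numbers $y_h:=8(3\lambda/8)^{2^{h-J}}$ satisfy $y_J=3\lambda$, $y_h^2=8y_{h+1}$ and $y_h\ge\lambda$. Downward induction gives $\|X\Pi_S\|\le y_0\le8\lambda^{2^{-J}}=8n^{-2b}$.

\emph{Proof of (ii).} Suppose that $X_h=Y+Z$ with $\|Y\|\le2\lambda$. Fix a pair $(u,\pi)$ and drop the subscripts. Write $x=y+z$, where $y$ and $z$ are the restrictions of row $u$ of $Y$ and $Z$ to $\pi$. Call the pair \emph{light} if $\omega\|z\|_1\le1$. For a light pair,
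\[
|\omega xx^\top-\omega yy^\top|_1=\omega\,|xz^\top+zx^\top-zz^\top|_1\le3\|z\|_1.
\]
For any other pair, $|\omega xx^\top|_1\le\|x\|_1\le1/\omega<\|z\|_1$.

Let $Y'$ be the sum of $\omega yy^\top$ over the light pairs. The two estimates give $|Q-Y'|_1\le3|Z|_1$. Since $\omega\le R$,
\[
0\preceq Y'\preceq R\sum_\pi\Pi_\pi Y^\top Y\Pi_\pi,\qquad\text{so}\qquad\|Y'\|\le4R\lambda^2\le2\lambda.
\]
Now write
\[
X_{h+1}=\big(Y'/2+(X_{h+1}-Q/2)\big)+(Q-Y')/2.
\]
The first term has norm at most $2\lambda$, and the second has absolute mass at most $\frac32|Z|_1$.

By induction, $X_J=Y_J+Z_J$ with $\|Y_J\|\le2\lambda$ and $|Z_J|_1\le(3/2)^J|Z|_1$, where $Z$ is now the matrix in the statement. Every $v\notin S$ has $|(Z_J)_{vv}|>\lambda$. This proves (ii).
\end{proof}

\subsection{Finding a signing that passes}\label{sec:seeds}

We use two published results.

\begin{fact}[\cite{nn93,aghp92}]\label{fact:bias}
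For $m\ge2$, $q\ge1$ and $0<\xi<1$, there is a multiset $\Omega\subseteq\{\pm1\}^m$ of size $O((q\log m/\xi)^2)$ on which every product of between $1$ and $q$ distinct coordinates has mean at most $\xi$ in absolute value. Each member can be computed deterministically in time $m\cdot(q\log(m/\xi))^{O(1)}$.
\end{fact}

\begin{fact}[Matrix Khintchine inequality; see \cite{t16}]\label{fact:nck}
For symmetric matrices of order at most $n$ and independent uniform signs,
\[
\E\tr\Big(\sum_is_iA_i\Big)^{2\ell}\le n\Big(2\ell\,\Big\|\sum_iA_i^2\Big\|\Big)^\ell.
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Apply Lemma~\ref{lem:boost} with $\eps:=4\gamma^c$. Then $T=O(\gamma^{-2c}\log n)$. The hypothesis of the lemma holds because $\gamma$ is small, and $5(T+1)\le n^b$ because $n$ is large. It remains to implement Eq.~\eqref{eq:oracle}.

Fix a batch and column weights. Write $M=M(s)=\sum_is_i\bar A_i$ for the matrix $M_t$, where the family $\bar A_i:=(T/2)A_i$, $i\in I_t$, is $(\delta T/2)$-small. Let $\ell$ be the least power of two that is at least $8\log n/\log(1/\gamma)$. Then
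\begin{equation}\label{eq:ell}
8\le\ell\le\frac{16\log n}{\log(1/\gamma)},\qquad\ell\delta T=O(\gamma^{1-2c}),\qquad\text{so}\quad\ell\delta T\le\gamma^{1/2}.
\end{equation}
Take $\Omega$ from Fact~\ref{fact:bias} with $q=2\ell$ and $\xi=\lambda^4$. We run the following test on every $s\in\Omega$.

\emph{The test.} Compute $X^{(0)}:=\mathsf{Sp}(M)$ and $X^{(h+1)}:=\mathsf{Sp}(X^{(h)\top}X^{(h)})$. These approximate $F_h:=2(M/4)^{2^h}$, which satisfy $F_0=M/2$ and $F_{h+1}=F_h^2/2$. Since $\|X^{(h)}\|\le1$ and $\|F_h\|\le1/2$, the errors $r_h:=\|X^{(h)}-F_h\|$ obey
\[
r_0\le\lambda/2,\qquad r_{h+1}\le\lambda/2+3r_h/4.
\]
After $\log\ell$ steps we have a matrix $X$ with $\|X-F\|\le2\lambda$, where $F:=2(M/4)^\ell\succeq0$.

Partition the columns into sets $V_0,\ldots,V_T$ of equal weight. Apply Lemma~\ref{lem:test} to the principal submatrix of $X$ on each $V_r$, obtaining $S_r\subseteq V_r$. Put $S:=\bigcup_rS_r$.

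\emph{The set $S$ is safe.} Part (i) gives $\|\Pi_{S_r}F\Pi_{S_r}\|\le8n^{-2b}+2\lambda\le10n^{-2b}$. The norm of a positive semidefinite block matrix is at most the sum of the norms of its diagonal blocks. Thus $\|\Pi_SF\Pi_S\|\le10(T+1)n^{-2b}\le2n^{-b}$. For a unit vector $x$ supported on $S$, Jensen's inequality yields
\[
\|Mx\|^\ell\le x^\top M^\ell x\le4^\ell n^{-b}.
\]
By Eq.~\eqref{eq:ell}, $\|M\Pi_S\|\le4n^{-b/\ell}\le4\gamma^c=\eps$.

\emph{For some $s\in\Omega$ the set $S$ is large.} Apply part (ii) with $Z$ equal to the principal submatrix of $F$ on $V_r$, and sum over $r$ with the weights. This gives
\begin{equation}\label{eq:rejected}
w(S^c)\le(3/2)^J\lambda^{-1}\sum_vw_v\|M^\ell e_v\|_1.
\end{equation}
Let $P:=(\sum_i|\bar A_i|)^\ell$, whose column sums are at most $1$. The square of $(M^\ell)_{uv}$ is a polynomial in $s$ of degree at most $2\ell$, and the absolute values of its coefficients sum to at most $P_{uv}^2$. Writing $\E_\Omega$ for the mean over $\Omega$ and $\E$ for the mean over all signings, we get
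\[
\E_\Omega(M^\ell)_{uv}^2\le\E(M^\ell)_{uv}^2+\lambda^4P_{uv}^2.
\]
Take square roots, sum over $u$, and apply Cauchy--Schwarz:
\[
\E_\Omega\|M^\ell e_v\|_1\le\big(n\,\E\tr M^{2\ell}\big)^{1/2}+\lambda^2.
\]
We have $\|\sum_i\bar A_i^2\|\le\sq{\sum_i|\bar A_i|^2}\le\delta T/2$. By Fact~\ref{fact:nck} and Eq.~\eqref{eq:ell}, the first term is at most
\[
n(\ell\delta T)^{\ell/2}\le n\gamma^{\ell/4}\le1/n\le\lambda^2.
\]
Eq.~\eqref{eq:rejected} now gives $\E_\Omega w(S^c)\le2(3/2)^J\lambda\bar w$. This is at most $\eps^2\bar w$, because $\eps^2\ge n^{-2c}$, $2c<a$, and $n$ is large. Returning the signing with the least $w(S^c)$ establishes Eq.~\eqref{eq:oracle}.

\emph{Running time.} The matrices have order at most $N$, so one test costs $\wO(ND^2\lambda^{-C_1})$ operations. There are $\wO(n^{8a})$ tests for each of the $T\le n^a$ batches. The total is $\wO(Nn^{2/j+(3C_1+9)a})\le\wO(Nn^\eta)$.
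\end{proof}

\section{Static and fully dynamic spectral sparsification}\label{sec:graph}

Section~\ref{sec:graph-main} states the result and the expander tools. Section~\ref{sec:sample} samples the edges of a graph, and Section~\ref{sec:piece} preserves the sample of an expander under deletions. Section~\ref{sec:stage} builds one fully dynamic stage, and Section~\ref{sec:compose} composes the stages.

\subsection{Main bound and expander tools}\label{sec:graph-main}

\begin{theorem}[Formal version of Theorem~\ref{thm:intro-graph}]\label{thm:graph}
For every $\eta>0$ there is a constant $C$ with the following property. Let $0<\eps<1/2$. Let $G$ be an initially empty simple graph on $n$ vertices that undergoes insertions and deletions of edges with weights in $[1,W]$. A deterministic algorithm maintains a reweighted subgraph that satisfies Eq.~\eqref{eq:sparsifier} and has at most $n(\log n/\eps)^C\log(2W)$ edges. The first $t$ updates take $\wO(tn^\eta)$ operations, where $\wO$ also hides polylogarithmic factors in $W$.
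\end{theorem}

Inserting the $m$ edges of a given graph proves the static statement. Until Section~\ref{sec:compose}, all graphs are unweighted, and $L_F:=\sum_{e\in F}L_e$ for an edge set $F$. For a graph with degrees $d_v$, put $\vol(S):=\sum_{v\in S}d_v$. The graph is a \emph{$\phi$-expander} if every cut $(S,S^c)$ has at least $\phi\min\{\vol(S),\vol(S^c)\}$ edges.

\begin{fact}[Expander decomposition~\cite{cgl20}]\label{fact:decomp}
For fixed $\eta>0$ there is $\phi=(\log n)^{-O(1)}$ such that a deterministic algorithm, given a graph with $m$ edges, partitions its vertices into sets that induce $\phi$-expanders, with at most $m/2$ edges between different sets. It takes $\wO(mn^\eta)$ time.
\end{fact}

By repeating this on the edges between the sets, we partition \emph{all} edges into $\phi$-expanders, with each vertex in $O(\log n)$ of them.

\begin{fact}[Expander pruning~\cite{sw19}]\label{fact:prune}
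There are absolute constants $0<c_0<1<C_0$ with the following property. Let $X$ be a $\phi$-expander with $m$ edges, and measure volumes by its initial degrees. Under at most $c_0\phi m$ online edge deletions, a deterministic algorithm maintains a growing vertex set $P$. After $i$ deletions, $\vol(P)\le C_0i/\phi$, and every cut $(S,U\setminus S)$ of the remaining graph on $U:=V(X)\setminus P$ has at least $c_0\phi\min\{\vol(S),\vol(U\setminus S)\}$ edges. The total time is $\wO(m+i/\phi^2)$.
\end{fact}

This is Theorem~1.3 of~\cite{sw19}, applied after adding $d_v$ loops at each vertex $v$. The loops are never deleted, so the guarantee refers to the initial degrees.

\subsection{Sampling by repeated signing}\label{sec:sample}

\begin{lemma}[Deterministic sampling]\label{lem:sample}
Let $X$ be a graph with $m$ edges, no isolated vertices, and degree matrix $\mathsf D$. Let $R\le n$ be a power of two and let $0<\theta<1/2$. In $\wO(mn^\eta)$ operations we can find disjoint edge sets $K,H$ with
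\[
|K|\le|V(X)|\,R(\log n/\theta)^{O(1)},\qquad|H|\le2m/R,
\]
such that $\mathcal E:=L_K+RL_H-L_X$ satisfies $\|\mathsf D^{-1/2}\mathcal E\mathsf D^{-1/2}\|\le\theta$.
\end{lemma}
\begin{proof}
Put $d:=R\lceil\log n/\theta\rceil^{C'}$ for a large integer constant $C'$. Let $K$ consist of the edges with an endpoint of degree less than $d$. If $d\ge n$, this is every edge and we are done. Otherwise split each vertex of degree $d_v\ge d$ into $\lceil d_v/d\rceil\le2d_v/d$ copies. Distribute the edges outside $K$ so that each copy receives at most $d$ of them. The split graph has at most $n^2$ vertices; denote its edge Laplacians by $\widetilde L_e$.

We halve its edge set $\log R$ times. Suppose that after $h$ rounds the maximum degree is at most $\Delta_h:=2d/2^h$. The matrices $\widetilde L_e/(2\Delta_h)$ are then $(1/\Delta_h)$-small. Apply Theorem~\ref{thm:sign} with order $n^2$ and parameter $\eta/2$. For large $C'$, it gives signs with
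\[
\Big\|\sum_es_e\widetilde L_e\Big\|\le2\Delta_h\cdot\frac\theta{8\log n}.
\]
Keep the edges with $s_e=1$ and double their weights, which were $2^h$. The weighted Laplacian changes by at most $\theta d/(2\log n)$ in norm, and by at most $\theta d/2$ over all rounds. The diagonal entries show that weighted degrees stay below $2d$. This justifies the degree bound in the next round.

Let $H$ be the final edge set. Given a vector $x$, assign the value $x_v$ to every copy of $v$. Then
\[
|x^\top\mathcal Ex|\le\frac{\theta d}2\sum_v\frac{2d_v}dx_v^2=\theta\,x^\top\mathsf Dx.
\]
Taking traces in $\mathcal E\preceq\theta\mathsf D$ gives $R|H|\le(1+\theta)m$.
\end{proof}

\subsection{One expander under deletions}\label{sec:piece}

The algorithm below may \emph{evict} an edge, which means that it hands the edge back to be stored elsewhere. An edge is \emph{live} until it is deleted or evicted.

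\begin{lemma}[A decremental sample]\label{lem:piece}
Let $X$ be a $\phi$-expander with $m$ edges, where $\phi$ is as in Fact~\ref{fact:decomp}. Let $R\le n$ be a power of two and let $0<\eps<1/2$. There is $p_0=(\log n/\eps)^{O(1)}$ such that, in $\wO(mn^\eta)$ operations, we can find disjoint edge sets with $|K|\le|V(X)|Rp_0$ and $|H|\le2m/R$ that support deletions of live edges in the following sense.
\begin{enumerate}
\item[(i)] After each deletion, the live edges of $K$ with weight $1$ and those of $H$ with weight $R$ form a $(1\pm\eps)$-spectral sparsifier of the graph of all live edges.
\item[(ii)] The first $f$ deletions cause at most $fRp_0$ evictions and $\wO(fRp_0)$ further operations.
\end{enumerate}
\end{lemma}
\begin{proof}
Define
\[
\rho:=\frac{(c_0\phi)^2\eps}8,\qquad\Lambda:=\lceil\log n\rceil+1,\qquad\theta:=\frac\rho\Lambda\sqrt{\frac\phi{2C_0}}.
\]
Take $K,H,\mathcal E$ from Lemma~\ref{lem:sample}. Write $\mathcal E=\sum_ey_eL_e$, so that $|y_e|\le R$. Run the pruning algorithm on $X$, with current sets $P$ and $U$. Let $F$ be the set of edges deleted by the user. For $v\in U$, maintain
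\[
r_v:=\sum_{u\in P:\ uv\in E(X)}y_{uv}=-(\mathcal E\mathbf 1_P)_v.
\]

\emph{The update rule.} Fix a sufficiently small absolute constant $c_1>0$. If a deletion makes $|F|>c_1\rho\phi m/R$, evict all live edges and stop. Otherwise pass the deletion to the pruning algorithm. Then, while some $v\in U$ satisfies
\begin{equation}\label{eq:flag}
\deg_F(v)>\rho d_v/R\qquad\text{or}\qquad|r_v|>\rho d_v,
\end{equation}
\emph{flag} $v$ and pass its remaining edges inside $U$ to the pruning algorithm as deletions, until $v$ enters $P$. Finally, evict the live edges that meet $P$.

\emph{Flagging does not cascade.} Consider any moment up to which the pruning algorithm has received $i\le c_0\phi m$ deletions. Then $i$ is at most $|F|$ plus the volume of the flagged vertices. Those flagged by the first condition in Eq.~\eqref{eq:flag} have total volume at most $2R|F|/\rho$.

For the second condition we use the dyadic argument of Rademacher and Menshov. Order $P$ by time of entry. Each earlier value $P'$ of this set is a prefix, and hence a disjoint union of at most $\Lambda$ dyadic intervals $I$. Each vertex lies in at most $\Lambda$ such intervals. Therefore
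\[
\sum_v\max_{P'}\frac{(\mathcal E\mathbf 1_{P'})_v^2}{d_v}\le\Lambda\sum_I\|\mathsf D^{-1/2}\mathcal E\mathbf 1_I\|^2\le\Lambda\theta^2\sum_I\vol(I)\le\Lambda^2\theta^2\vol(P).
\]
A vertex flagged by the second condition contributes more than $\rho^2d_v$ to the left side. The total volume of these vertices is thus at most
\[
(\Lambda\theta/\rho)^2\vol(P)\le\frac\phi{2C_0}\cdot\frac{C_0i}\phi=\frac i2.
\]
It follows that $i\le|F|+2R|F|/\rho+i/2$, and so
\begin{equation}\label{eq:cascade}
i\le6R|F|/\rho\le6c_1\phi m.
\end{equation}
For small $c_1$, the limit in Fact~\ref{fact:prune} is never reached, and $\vol(P)<m$. Since $d_v\le m$ and the total volume is $2m$, the set $U$ has at least two vertices. A flagged vertex cannot remain isolated in $U$, so it does enter $P$. After each update, the live edges are exactly the edges of $X$ inside $U$ that are not in $F$.

Before the final eviction, at most $\vol(P)=O(R|F|/(\rho\phi))$ edges are evicted. The final eviction removes at most $m<R|F|/(c_1\rho\phi)$ edges. Maintaining the numbers $r_v$ costs $\wO(\vol(P))$ operations. Together with Eq.~\eqref{eq:cascade}, this proves (ii).

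\emph{Accuracy.} For $x$ supported on $U$,
\[
\sum_{uv\text{ live}}y_{uv}(x_u-x_v)^2=x^\top\mathcal Ex-\sum_{v\in U}r_vx_v^2-\sum_{uv\in F,\ u,v\in U}y_{uv}(x_u-x_v)^2.
\]
No vertex of $U$ satisfies Eq.~\eqref{eq:flag}. The three terms on the right are therefore bounded in absolute value by $\theta$, $\rho$ and $2\rho$ times $\sum_{v\in U}d_vx_v^2$. The left side is unchanged when a constant is subtracted from $x$ on $U$. Its absolute value is consequently at most
\[
4\rho\min_\mu\sum_{v\in U}d_v(x_v-\mu)^2\le\frac{8\rho}{(c_0\phi)^2}\sum_{uv\text{ live}}(x_u-x_v)^2=\eps\sum_{uv\text{ live}}(x_u-x_v)^2.
\]
The inequality is Cheeger's inequality, applied with the cut guarantee of Fact~\ref{fact:prune}. This proves (i).
\end{proof}

\subsection{One fully dynamic stage}\label{sec:stage}

\begin{lemma}[One stage]\label{lem:stage}
Let $0<\eps<1/2$. There is $p=(\log n/\eps)^{O(1)}$, $p\ge2$, such that the following holds for every power of two $R\le n$. For an initially empty dynamic graph $G$ that never has more than $\bar m$ edges, a deterministic algorithm maintains disjoint sets $K,H\subseteq E(G)$ with
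\[
(1-\eps)L_G\preceq L_K+RL_H\preceq(1+\eps)L_G,\qquad|K|\le nRp,\qquad|H|\le p\bar m/R.
\]
During the first $t$ updates it makes at most $tRp$ changes to $K$ and at most $tp$ changes to $H$, and it uses $\wO(tRpn^\eta)$ operations.
\end{lemma}
\begin{proof}
Store the edges in buckets $0,\ldots,h_*$, where $h_*:=\lceil2\log n\rceil$. Each bucket is partitioned into $\phi$-expanders, and each expander runs Lemma~\ref{lem:piece}. Let $K$ and $H$ be the unions of the live parts of their sets. The spectral guarantee follows by summing over the expanders.

Pass each deletion to the expander that holds the edge. When that update is complete, insert the evicted edges again, one at a time. On the $\tau$th insertion, counting these reinsertions, let $h\le h_*$ be maximal with $2^h\mid\tau$. Empty buckets $0,\ldots,h$, and rebuild bucket $h$ from their live edges and the new edge.

Bucket $h$ is built with at most $\min\{2^h,\bar m\}$ edges, and at most once in every $2^h$ insertions. For $h=h_*$ the size bound uses $2^{h_*}\ge n^2$. By Lemma~\ref{lem:piece}, the first $t$ updates cause at most $t(1+Rp_0)$ insertions. All expanders ever built therefore have
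\[
Z=O(tRp_0\log n)
\]
edges in total. At most $Z$ edges ever enter $K$, and at most $2Z/R$ ever enter $H$, counted with multiplicity. Every departure is preceded by an entry. The work is $\wO(Zn^\eta+tRp_0)$.

Finally, each vertex lies in $O(\log^2n)$ current expanders, so $|K|=O(nRp_0\log^2n)$. Summing over the buckets gives $|H|=O(\bar m\log n/R)$.
\end{proof}

\subsection{Composing the stages}\label{sec:compose}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We may assume that $\eta\le1/4$ and that $n$ is large. First let $G$ be unweighted. Use Lemma~\ref{lem:stage} with accuracy $\eps/\log n$, and let $p$ be its parameter. If $p>n^{\eta^2}$, then $G$ itself has at most $np^{1/\eta^2}$ edges and we output it. Assume from now on that $p\le n^{\eta^2}$.

We arrange stages in a binary tree. A node with parameter $\Delta$ holds a graph with at most $n\Delta$ edges. The root holds $G$, with $\Delta=n$. A node is a leaf if $\Delta\le p^8$. Otherwise it runs Lemma~\ref{lem:stage}, where $R$ is the largest power of two not exceeding $\min\{n^\eta,\sqrt\Delta\}$. One child holds $K$ and has parameter $Rp$. The other holds $H$, has parameter $p\Delta/R$, and carries an additional weight factor $R$. After each update, a node passes its net changes to its children, deletions first. The output is the union of the weighted graphs at the leaves.

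Consider a path from the root. While $\Delta>n^{2\eta}$, a step to $H$ divides $\Delta$ by at least $n^{\eta/2}$, and a step to $K$ brings it to at most $n^{2\eta}$. This part of the path has at most $2/\eta+1$ steps, and only its last step can go to $K$. It multiplies the number of updates by at most $p^{2/\eta+1}n^\eta\le n^{4\eta}$.

Once $p^8<\Delta\le n^{2\eta}$, both children have parameter at most $2p\sqrt\Delta\le\Delta^{3/4}$. A step multiplies the number of updates by at most $Rp\le\Delta^{5/8}$. The product of these factors over the rest of the path is at most
\[
(n^{2\eta})^{(5/8)\sum_{i\ge0}(3/4)^i}=n^{5\eta}.
\]

The tree thus has depth $O(\log\log n)$ and $(\log n)^{O(1)}$ nodes. Each node receives at most $tn^{9\eta}$ updates and spends $\wO(n^{3\eta})$ amortized operations on each. The total work is $\wO(tn^{12\eta})$. The leaves contain $np^8(\log n)^{O(1)}$ edges, and their union approximates $L_G$ within $(1\pm\eps/\log n)^{O(\log\log n)}$, which is within $1\pm\eps$. Replacing $\eta$ by $\eta/12$ proves the unweighted case.

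For weighted graphs, we again output $G$ if $1/\eps\ge n$. Otherwise round each weight down to a power of $1+\eps/3$. Treat each of the $O(\eps^{-1}\log(2W))$ weight classes separately with accuracy $\eps/3$. An update affects only one class, and a class is initialized when its first edge arrives.
\end{proof}

\section{Numerical precision}\label{sec:precision}

For unweighted graphs, the algorithms can be run on words of $O(\log n)$ bits. The certificate in Lemma~\ref{lem:cert} uses integers of polynomial size, since the total weight in Lemma~\ref{lem:boost} stays below $n(1+\eps^2)^T$. The products used to form the batches also have polynomial size. Evaluating them with inverse-polynomial relative error is enough, because $1/2+\log e<2$. The remaining real computations produce inputs to Lemma~\ref{lem:entries}. That lemma begins by truncating its input to $O(\log n)$ bits and leaves $\lambda/4$ of its error allowance unused, so these inputs need only inverse-polynomial accuracy, rounded toward zero.

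\end{document}
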